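\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{mathptmx}
\usepackage[margin=1in]{geometry}

\newcommand{\e}{\mathbb{E}}
\newcommand{\te}{\widetilde{\mathbb{E}}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\PP}{{\cal P}}
\newcommand{\CC}{{\cal C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\begin{document}

\title{The $1$-RSB formula for the independence ratio\\ of sparse Erd\H{o}s--R\'enyi graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We compute the limiting density of the largest independent set in the Erd\H{o}s--R\'enyi graph $G(n,d/n)$ for every sufficiently large constant $d$, and show that it is given by the $1$-RSB formula of the cavity method. Such a formula was previously known for random regular graphs. We also prove that the frozen vertices of the clusters of large independent sets are described by survey propagation. The proof uses cavity equations for an exchangeable array indexed by the clusters, together with a monotonicity argument showing that the clusters are rigid.
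\end{abstract}

\section{Introduction and main result}

In \cite{DSS}, Ding, Sly and Sun found the size of the largest independent set of a random $d$-regular graph for all large $d$. Their answer confirms the $1$-step replica symmetry breaking ($1$-RSB) solution given by the zero temperature cavity method of M\'ezard and Parisi \cite{MP}. For the Erd\H{o}s--R\'enyi graph of average degree $d$, the corresponding solution was written down in \cite{Zhou,WZ}, in the language of vertex covers. Because the degrees fluctuate, its order parameter is a probability distribution instead of a number. This is a serious obstacle for the second moment method of \cite{DSS}, as one can see from the solution of the random $K$-sat model in \cite{DSS2}, and the formula has remained a conjecture. We will prove it for all large $d$.

Let us recall what is known. For $d\leq e$, the independence ratio is found by leaf removal \cite{KS}. For large $d$, Frieze \cite{Frieze} determined it up to an error $o(1/d)$, and Dani and Moore \cite{DM} made the error smaller. The existence of the limit for all $d$ is due to Bayati, Gamarnik and Tetali \cite{BGT}. The interpolation method \cite{FL,PT} shows that the $1$-RSB formula is an upper bound. Very recently, the general M\'ezard--Parisi formula for diluted models was proved in \cite{OpenAI,PMP}. The class of models in \cite{OpenAI} includes the hard-core model with softened constraints, so the independence ratio is the zero temperature limit of an infimum over hierarchies of arbitrary depth. That formula does not say whether any finite depth is enough, and we will not use it. Our result says that, for large $d$, one step is enough and the fields can be taken in $\{0,1\}$.

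The idea of the proof comes from the work of Panchenko \cite{P1RSB} on diluted $p$-spin models. There, the magnetizations inside the pure states form an exchangeable array, whose Aldous--Hoover representation contains a hidden variable attached to each pure state. The cavity equations are written directly for this array, with a change of density that involves the Parisi parameter, and are then used to eliminate the hidden variable. What is left is the M\'ezard--Parisi ansatz. We will follow the same plan, with clusters of independent sets in place of pure states. However, in \cite{P1RSB} the overlap is assumed to take only two values, and we can make no such assumption. It will be replaced by three arguments: a comparison with the planted graph, which controls the inside of a cluster; a contraction estimate, which controls the correlations between clusters; and a continuity argument, which finds the Parisi parameter.

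Let $G(n,p)$ be the graph on $[n]=\{1,\ldots,n\}$ in which pairs are joined independently with probability $p$, and let $G_n=G(n,d/n)$. We write $\alpha(G)$ for the largest size of an independent set in $G$. By \cite{BGT}, for every $d>0$ there is a constant $\alpha_d$ such that
\begin{equation}
\frac{1}{n}\,\alpha\bigl(G(n,p)\bigr)\to\alpha_d \ \mbox{ in probability whenever } np\to d,
\label{BGT}
\end{equation}
and, by \cite{Frieze},
\begin{equation}
\alpha_d=\bigl(2+o(1)\bigr)\frac{\log d}{d}\ \mbox{ as } d\to\infty.
\label{Frieze}
\end{equation}
These are the only results about independent sets that we will quote.

\medskip
\noindent
\textbf{The $1$-RSB formula.}
Take $y>0$ and a probability measure $\pi$ on $[0,1]$. Let $\eta,\eta_1,\eta_2,\ldots$ be i.i.d.\ with law $\pi$, let $N$ be an independent Poisson variable with mean $d$, and set
\begin{equation}
\theta=1-e^{-y},\qquad w=e^y\prod_{j\leq N}(1-\eta_j).
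\label{defw}
\end{equation}
The $1$-RSB functional is
\begin{equation}
\PP(y,\pi)=\frac1y\,\e\log(1+\theta w)-\frac{d}{2y}\,\e\log(1-\theta\eta_1\eta_2),
\label{defP}
\end{equation}
and the survey propagation equation for $\pi$ is the equality in distribution
\begin{equation}
\eta\stackrel{d}{=}\frac{w}{1+\theta w}.
\label{SP}
\end{equation}
In the physical picture, large independent sets form clusters, and a cluster whose largest sets have size $k$ receives the weight $e^{yk}$. The survey $\eta$ of a vertex is the probability that it belongs to all the largest sets of a random cluster.

\begin{theorem}\label{Th1}
There exists $d_0$ such that, for all $d\geq d_0$,
\begin{equation}
\alpha_d=\min_{y,\pi}\PP(y,\pi).
\label{main}
\end{equation}
The minimum is attained at a pair $(y_*,\pi_*)$ that satisfies (\ref{SP}) and $\partial_y\PP(y_*,\pi_*)=0$.
\end{theorem}

The last condition is known as the vanishing of the complexity. Theorem \ref{Th2} below will specify which solution of (\ref{SP}) is the relevant one and will justify the physical picture. We make no attempt to obtain a reasonable value of $d_0$. Some restriction on $d$ should be expected, since for regular graphs of small degree the $1$-RSB bound is not sharp \cite{Harangi}.

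In Section \ref{Sec2} we will define the clusters and obtain some crude information about them from first moments. In Section \ref{Sec3} we will show that a typical cluster responds additively to the removal of a few vertices. This leads to the cavity equations in Section \ref{Sec4}, and in Section \ref{Sec5} we will use them to eliminate the hidden variable. Theorem \ref{Th2} is proved in Section \ref{Sec6} and Theorem \ref{Th1} in Section \ref{Sec7}.

\section{Properties of clusters via first moments}\label{Sec2}

From now on $d$ is large and fixed, and $n$ is large depending on $d$. Constants $c>0$ and those implicit in $O(\cdot)$ may depend on $d$. Let
$$
L=\log d,\qquad \ell=\frac{nL}{d},\qquad \eps=10^{-7},\qquad g(x)=x-\frac{x^2}{2}.
$$
Until Section \ref{Sec7}, we will assume that $y\in[y_-,y_+]$, where $y_-=0.995L$ and $y_+=1.05L$.

\medskip
\noindent
\textbf{Separated graphs.}
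We call a graph $G$ on $n$ vertices \emph{separated} if it has the following properties.
\begin{enumerate}
\item[(a)] For every $x$, there are at most $\exp((g(x)+\eps)\ell L)$ independent sets of size $x\ell$.
\item[(b)] If two independent sets have sizes $x_1\ell$ and $x_2\ell$ and their intersection has size $x_{12}\ell$, then $g(x_{12})\leq g(x_1)+g(x_2)+\eps$.
\item[(c)] There are no sets $A\subseteq B$ with $1.69\ell\leq|A|\leq1.8\ell$ and $|B|\geq2.16\ell$ such that no vertex of $A$ has a neighbor in $B$.
\end{enumerate}
It will be important that these properties are preserved when edges are added. We call $G$ \emph{good} if it is separated and $\alpha(G)\geq(2-\eps)\ell$. Property (b) is the familiar overlap gap, see \cite{CE,GS}.

\begin{lemma}\label{LemGood}
For $p=d/n$ and for $p=d/(n+1)$, the graph $G(n,p)$ is good with probability at least $1-e^{-cn}$.
\end{lemma}
\noindent\textbf{Proof.}
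Since $\binom nk d^{-k}\leq(1+1/d)^n$, up to three disjoint sets of given sizes, with total size $x\ell$, can be chosen in at most $d^{x\ell}e^{3n/d}\leq\exp((x+\eps/2)\ell L)$ ways. A given collection of $u\ell^2-O(n)$ pairs contains no edge with probability at most $\exp(-u\ell L+O(1))$. Therefore, for given sizes, the expected numbers of the configurations in (a), (b) and (c) are at most $\exp((\kappa+\eps/2)\ell L+O(1))$, where $\kappa$ equals, respectively,
$$
g(x),\qquad g(x_1)+g(x_2)-g(x_{12}),\qquad b(1-a)+\frac{a^2}{2},
$$
with $|A|=a\ell$ and $|B|=b\ell$. The last expression is at most $-0.06$ when $1.69\leq a\leq1.8$ and $b\geq2.16$. Markov's inequality and a sum over the sizes give (a), (b) and (c). The lower bound on $\alpha(G)$ follows from (\ref{BGT}), (\ref{Frieze}) and Azuma's inequality for vertex exposure.
\qed

\medskip
\noindent
\textbf{Clusters.}
Let $G$ be separated. By (a), $\alpha(G)\leq(2+\eps)\ell$. Call an independent set \emph{large} if its size is at least $1.98\ell$. Since $2g(1.98)+\eps<g(0.1)=g(1.9)$, property (b) shows that any two large sets satisfy
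\begin{equation}
|I\cap J|<0.1\ell\quad\mbox{ or }\quad|I\cap J|>1.9\ell.
\label{gap}
\end{equation}
In the second case $|I\setminus J|\leq0.11\ell$. Together with (\ref{gap}), this shows that the second case is an equivalence relation, and we call its classes \emph{clusters}. For a cluster $\gamma$, let $\alpha(\gamma)$ be the largest size of a set in $\gamma$, and call the sets of this size in $\gamma$ \emph{optimal}. A vertex $v$ is \emph{frozen} in $\gamma$ if it belongs to all the optimal sets. We write $h_v(\gamma)=1$ in this case and $h_v(\gamma)=0$ otherwise.

\begin{lemma}\label{LemFrozen}
Every cluster has between $1.8\ell$ and $2.01\ell$ frozen vertices, and two different clusters have fewer than $0.1\ell$ frozen vertices in common.
\end{lemma}
\noindent\textbf{Proof.}
Only the lower bound needs a proof, and we adapt an argument of Hajnal \cite{Hajnal}. List the optimal sets of $\gamma$ as $I_1,I_2,\ldots$, and let $A_k$ and $B_k$ be the intersection and the union of the first $k$ of them. No vertex of $A_k$ has a neighbor in $B_k$, so $A_k\cup(I_{k+1}\cap B_k)$ is independent. If $|A_k|\geq1.8\ell$ then this set has size at most $\alpha(\gamma)$, because if it is large then it lies in the cluster of $I_1$. Hence
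$$
|B_{k+1}|-|B_k|=\alpha(\gamma)-|I_{k+1}\cap B_k|\geq|A_k|-|A_{k+1}|.
$$
Also, $|A_k|-|A_{k+1}|\leq|I_1\setminus I_{k+1}|\leq0.11\ell$. If there were a first $k$ with $|A_k|<1.8\ell$, we would have $|A_k|\geq1.69\ell$ and $|B_k|\geq2\alpha(\gamma)-|A_k|\geq2.16\ell$, contrary to (c).
\qed

\medskip
\noindent
\textbf{The Gibbs measure on clusters.}
If $G$ is separated and has at least one cluster, we define
\begin{equation}
Z(G)=\sum_\gamma e^{y\alpha(\gamma)},\qquad \mu_G(\gamma)=\frac{e^{y\alpha(\gamma)}}{Z(G)},
\end{equation}
and write $\la\,\cdot\,\ra$ for the average over i.i.d.\ replicas $\gamma_1,\gamma_2,\ldots$ from $\mu_G$. Let $\Lambda(G)=\log Z(G)$ if $G$ is good and $\Lambda(G)=0$ otherwise, so that $0\leq\Lambda(G)\leq(y+1)n$, and let
$$
F_n(y)=\e\Lambda(G_n).
$$
The \emph{spin array} of $G$ is the array $h_i^r=h_i(\gamma_r)$, indexed by sites $i$ and replicas $r$. Its entries are set to zero if $G$ is not good or if $i$ is not a vertex. Finally, let $\CC$ be the compact set of the laws of random variables $\eta\in[0,1]$ such that
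\begin{equation}
1.8L\leq d\,\e\eta\leq2.01L,\qquad d\,\e\eta^2\leq0.1L.
\label{defC}
\end{equation}
Most of the paper is devoted to the following result.

\begin{theorem}\label{Th2}
For large $d$, there exists $y_*\in(y_-,y_+)$ such that, for each $y\in[y_-,y_*]$, the equation (\ref{SP}) has a unique solution $\pi_y$ in $\CC$, and
\begin{equation}
\lim_{n\to\infty}\frac{F_n(y)}{ny}=
\begin{cases}
\PP(y,\pi_y) & \mbox{if } y_-\leq y\leq y_*,\\
\alpha_d & \mbox{if } y_*\leq y\leq y_+.
\end{cases}
\label{Th2eq}
\end{equation}
For $y<y_*$, the spin array of $G_n$ converges in distribution. In the limit, given i.i.d.\ variables $(\eta_i)$ with law $\pi_y$, the entries $h_i^r$ are independent Bernoulli variables with means $\eta_i$.
\end{theorem}

We end this section by checking that the cutoff $1.98\ell$ does not interfere with small changes of the graph. Let $G$ be good and write $y=bL$. If $1.98\leq x\leq1.986$ then
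$$
g(x)+\eps+bx-b(2-\eps)=(2-x)\Bigl(\frac x2-b\Bigr)+(1+b)\eps\leq-10^{-5}.
$$
By (a) and the bound $Z(G)\geq e^{y\alpha(G)}$, this gives
\begin{equation}
\mu_G\bigl(\alpha(\gamma)\leq1.986\ell\bigr)\leq e^{-cn}.
\label{shallow}
\end{equation}
We call a cluster \emph{deep} if $\alpha(\gamma)\geq1.983\ell$.

\begin{lemma}\label{LemCompare}
Let $G$ be a good graph on $[n]$. Let $G^+$ be a good graph obtained from $G$ by adding either one vertex with its incident edges, or $k\leq\sqrt n$ edges. Then there is an injective map $\gamma\mapsto\gamma^+$ from the deep clusters of $G$ to the clusters of $G^+$, whose image has $\mu_{G^+}$-measure at least $1-e^{-cn}$, with the following property. An independent set $J$ of $G^+$ with $|J|\geq1.981\ell$ belongs to $\gamma^+$ if and only if $J\cap[n]\in\gamma$.
\end{lemma}
\noindent\textbf{Proof.}
Any such $J$ is large in $G^+$, and its trace $J\cap[n]$ is large in $G$. Taking traces changes the size of an intersection by at most one. By (\ref{gap}) for both graphs, two such sets are in the same cluster if and only if their traces are. This defines an injection from the clusters of $G^+$ that contain such a set to the clusters of $G$. Every deep cluster $\gamma$ is in its image, because an optimal set of $\gamma$ becomes independent in $G^+$ after at most $\sqrt n$ vertices are removed. Let $\gamma^+$ be the preimage of $\gamma$. A cluster of $G^+$ containing a set of size greater than $1.986\ell$ is mapped to a deep cluster, so the claim about the measure follows from (\ref{shallow}) for $G^+$.
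\qed

\medskip
Let $\Delta(\gamma)=\alpha(\gamma^+)-\alpha(\gamma)$ for deep $\gamma$, and $\Delta(\gamma)=0$ otherwise. Then $\Delta\in\{0,1\}$ when a vertex is added, and $-k\leq\Delta\leq0$ when $k$ edges are added. By (\ref{shallow}) and Lemma \ref{LemCompare}, uniformly over such pairs of graphs,
\begin{equation}
\Lambda(G^+)-\Lambda(G)=\log\la e^{y\Delta}\ra+o(1).
\label{increment}
\end{equation}
For the same reason, up to an error $o(1)$ in total variation, $\mu_{G^+}$ is the law of $\gamma^+$ when $\gamma$ has the density $e^{y\Delta}/\la e^{y\Delta}\ra$ with respect to $\mu_G$. In particular, the values of $\Lambda$ on two good graphs that differ in one edge are within $y+1$ of each other. The Efron--Stein inequality and Lemma \ref{LemGood} now give, for both values of $p$,
\begin{equation}
{\rm Var}\,\Lambda\bigl(G(n,p)\bigr)\leq n^2p\,(y+1)^2+O(n^4e^{-cn})=O(n).
\label{variance}
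\end{equation}

\section{Rigidity of the clusters}\label{Sec3}

In this section and the next, $G=G(n,p)$ with $p=d/(n+1)$. For a deep cluster $\gamma$ and a set of vertices $W$ of bounded size, consider the cost of avoiding $W$,
$$
D_\gamma(W)=\alpha(\gamma)-\max\bigl\{|J| : J\in\gamma,\ J\cap W=\emptyset\bigr\}.
$$
Clearly, $0\leq D_\gamma(W)\leq|W|$ and $D_\gamma(\{v\})=h_v(\gamma)$. Our goal is to show that this cost is additive.

\begin{theorem}\label{ThAdd}
Fix $k\geq1$. With probability tending to one, $G$ is good and a cluster $\gamma$ sampled from $\mu_G$ is deep and satisfies
\begin{equation}
D_\gamma(W)=\sum_{v\in W}h_v(\gamma)\ \mbox{ for all } W\subseteq[k].
\label{additive}
\end{equation}
\end{theorem}

Let the \emph{peak} of a cluster be the first of its optimal sets in the lexicographic order. For $I\subseteq[n]$, let $\nu_G(I)=\mu_G(\gamma)$ if $G$ is separated and $I$ is the peak of a cluster $\gamma$, and let $\nu_G(I)=0$ otherwise. Thus $\sum_I\nu_G(I)\leq1$. The next observation allows us to treat the edges at the peak as if they were at least as likely as in the graph where $I$ is planted.

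\begin{lemma}\label{LemMono}
If $G'$ is obtained from $G$ by adding edges and $I$ is independent in $G'$, then $\nu_{G'}(I)\geq\nu_G(I)$.
\end{lemma}
\noindent\textbf{Proof.}
Suppose that $\nu_G(I)>0$. Then $G'$ is also separated. Its clusters are obtained from those of $G$ by discarding the sets that are no longer independent. No cluster splits, since the equivalence relation depends only on $|I\cap J|$. Therefore, $Z(G')\leq Z(G)$ and $I$ is still a peak.
\qed

\medskip
Let $I$ be the peak of $\gamma$. By a \emph{move} we mean a connected component $C$ of the subgraph induced on $I\triangle J$, for some $J\in\gamma$. If $B=C\cap I$ and $S=C\setminus I$, then all the edges in $C$ join $S$ to $B$, there are no edges between $S$ and $I\setminus B$, and $|B|\leq0.11\ell$. The set $I\triangle C$ is independent, and it belongs to $\gamma$ if it is large. Hence the \emph{cost} $|B|-|S|$ of the move is nonnegative.

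\begin{lemma}\label{LemMoves}
Fix a vertex $v$ and integers $R\geq k\geq1$. The probability that $G$ is good, the peak $I$ of a cluster sampled from $\mu_G$ contains $v$, and some move of cost at most $k$ contains $v$ and has at least $3R$ vertices, is at most $3\sum_{s\geq R}d^{-0.7s}$.
\end{lemma}
\noindent\textbf{Proof.}
We first discard sets with too many edges. The expected number of trees in $G$ that contain $v$ and have $t$ vertices is
$$
\binom{n-1}{t-1}t^{t-2}p^{t-1}\leq(ed)^t.
$$
Suppose that $t\leq\ell$. Given that a tree is present, the number of other edges touching its vertex set is binomial with mean at most $dt$, and the number of other edges inside this set is binomial with mean at most $Lt$. A binomial variable with mean at most $u$ exceeds $9u$ with probability at most $e^{-9u}$. Therefore, outside an event of probability at most $\sum_{t\geq R}d^{-t}$, every connected set containing $v$, of size $t\in[R,\ell]$, touches at most $10dt$ edges and contains at most $10Lt$ edges.

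Given a set $I$ with $1.98\ell\leq|I|\leq2.01\ell$, call $(S,B)$ an \emph{$s$-pair} if
\begin{enumerate}
\item[(i)] $v\in B\subseteq I$, $S\cap I=\emptyset$, $|S|=s$ and $|B|\leq\min(2s,0.11\ell)$;
\item[(ii)] the edges between $S$ and $B$ connect $S\cup B$, and there are at most $30Ls$ of them;
\item[(iii)] the degrees of the vertices in $B$ add up to at most $30ds$.
\end{enumerate}
Let $T$ be the number of edges between $S$ and $I\setminus B$. Let $X_s(I)$ be the number of $s$-pairs with $T=0$, and $Y_s(I)$ the number of $s$-pairs with $T\leq5Ls$. A move as in the statement has $s=|S|\geq R$, $|B|\leq s+k\leq2s$ and $|C|\leq\min(3s,\ell)$. Outside the discarded event, it is counted by $X_s(I)$. It remains to prove that
\begin{equation}
\e\sum_I\nu_G(I)X_s(I)\leq2d^{-0.7s}.
\label{Xs}
\end{equation}

Fix $I,S,B$ satisfying (i), and let $G_0$ be $G$ with the edges between $S$ and $I\setminus B$ removed. The event $E$ that (ii) and (iii) hold depends only on $G_0$. The variable $T$ is independent of $G_0$ and binomial with parameters $s|I\setminus B|$ and $p$. Since $1.87\ell\leq|I\setminus B|\leq2.01\ell$, we have $\p(T=0)\leq d^{-1.8s}$ and $\p(T\leq5Ls)\geq1/2$. By Lemma \ref{LemMono}, $\nu_G(I)\geq\nu_{G_0}(I)$, so
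$$
\e\,\nu_G(I){\bf 1}_E{\bf 1}_{\{T=0\}}
=\p(T=0)\,\e\,\nu_{G_0}(I){\bf 1}_E
\leq2d^{-1.8s}\,\e\,\nu_G(I){\bf 1}_E{\bf 1}_{\{T\leq5Ls\}}.
$$
Summing over $I,S,B$, we see that (\ref{Xs}) will follow from the deterministic bound $Y_s(I)\leq d^{1.1s}$.

To prove this bound, keep only the edges of $G$ between $I$ and its complement. Explore $S\cup B$ from $v$ by breadth-first search. When a vertex is processed, go through its neighbors in increasing order, writing $1$ for each newly discovered element of $S\cup B$ and $0$ for every other neighbor. Record the digits produced by the vertices of $B$ in one string and those produced by the vertices of $S$ in another. For a pair counted by $Y_s(I)$, the first string has length at most $30ds$ and contains $s$ ones, while the second has length at most $35Ls$ and contains at most $2s$ ones. Pad both strings with zeros to the maximal length. Given $G$, $I$ and $v$, they determine the whole search, and so they determine $(S,B)$. Thus
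$$
Y_s(I)\leq(30ed)^s\Bigl(\frac{35eL}{2}\Bigr)^{2s}\leq d^{1.1s}
$$
for large $d$.
\qed

\medskip
\noindent\textbf{Proof of Theorem \ref{ThAdd}.}
Fix $R\geq k$. With probability tending to one, $G$ is good, $\gamma$ is deep, and the vertices $1,\ldots,k$ are at distance greater than $6R+1$ from each other. Let $I$ be the peak of $\gamma$. By Lemma \ref{LemMoves}, at the price of a probability that tends to zero as $R\to\infty$, we can also assume that every move of cost at most $k$ that meets $I\cap[k]$ has fewer than $3R$ vertices. We will check (\ref{additive}) under these assumptions. Note that $h_v(\gamma)=0$ for $v\notin I$.

Let $J$ attain the maximum in $D_\gamma(W)$. The costs of the components of $I\triangle J$ are nonnegative and add up to $D_\gamma(W)\leq k$. Hence different vertices $v\in W\cap I$ lie in different components $C_v$. Since $I\triangle C_v$ belongs to $\gamma$ and avoids $v$, the cost of $C_v$ is at least $h_v(\gamma)$. This proves that $D_\gamma(W)\geq\sum_{v\in W}h_v(\gamma)$.

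Conversely, for each $v\in W\cap I$, take $J_v$ attaining the maximum in $D_\gamma(\{v\})$ and let $C_v$ be the component of $v$ in $I\triangle J_v$. Its cost is at most $h_v(\gamma)$. These moves have fewer than $3R$ vertices, so they are disjoint, no edge joins two of them, and $C_v\cap W=\{v\}$. Therefore, $I\triangle\bigcup_vC_v$ is an independent set in $\gamma$ that avoids $W$, which gives the opposite inequality.
\qed

\section{Cavity equations for the clusters}\label{Sec4}

Following Aizenman, Sims and Starr \cite{ASS}, we construct both $G_{n+1}$ and $G_n$ from $G=G(n,d/(n+1))$. To get $G_{n+1}$, we add a vertex labelled $0$ and join it to each old vertex with probability $d/(n+1)$. To get $G_n$, we select each pair with probability $d/(n(n+1-d))$ and make it an edge. The number of neighbors of $0$ and the number of selected pairs are binomial, and converge to Poisson variables $N$ and $N'$ with means $d$ and $d/2$. Let $\Delta$ and $\Delta'$ be the corresponding changes of $\alpha(\gamma)$. By Lemma \ref{LemGood} and (\ref{increment}),
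\begin{equation}
F_{n+1}(y)-\e\Lambda(G)=\e\log\la e^{y\Delta}\ra+o(1),\qquad
F_n(y)-\e\Lambda(G)=\e\log\la e^{y\Delta'}\ra+o(1).
\label{ASS}
\end{equation}
Here and below, expectations of Gibbs averages are restricted to the event that the three graphs are good and at most $\sqrt n$ pairs are selected, whose complement has probability $o(1/n)$. Both right hand sides are bounded, so
\begin{equation}
F_{n+1}(y)-F_n(y)=O(1).
\label{bounded}
\end{equation}

We will compute the limits in (\ref{ASS}) when no single cluster carries a noticeable weight. More precisely, suppose that for some $\delta>0$ and all $n$ in an infinite sequence,
\begin{equation}
F_n(y)\geq ny(\alpha_d+\delta).
\label{high}
\end{equation}
Pass to a subsequence along which the spin array of $G$ converges in distribution. The limit is exchangeable in the sites and in the replicas. By the Aldous--Hoover theorem \cite{Aldous,Hoover}, there is a measurable function $f:[0,1]^3\to[0,1]$ such that, given i.i.d.\ uniform variables $\omega,(\omega_r),(\omega^i)$, the limiting spins $h_i^r$ are independent Bernoulli variables with means
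\begin{equation}
\eta_i^r=f(\omega,\omega_r,\omega^i).
\label{AH}
\end{equation}
The variable $\omega_r$ is the hidden variable that we want to eliminate.

\begin{lemma}\label{LemApriori}
For almost all $(\omega,\omega_r)$, the conditional law of $\eta_i^r$ belongs to $\CC$.
\end{lemma}
\noindent\textbf{Proof.}
By (\ref{high}), (\ref{ASS}), (\ref{variance}) and (\ref{BGT}), we have $\Lambda(G)\geq y\alpha(G)+ny\delta/2$ with probability tending to one. On this event every cluster has measure at most $e^{-ny\delta/2}$, so $\gamma_1\neq\gamma_2$ with probability tending to one. By symmetry, the averages of $h_i^1$ and of $h_i^1h_i^2$ over $i\leq k$ differ from the averages over $i\leq n$ by $O(k^{-1/2})$ in $L^2$. Letting $n\to\infty$ and then $k\to\infty$ in Lemma \ref{LemFrozen}, we get, almost surely,
$$
1.8L\leq d\int_0^1\!f(\omega,\omega_1,x)\,dx\leq2.01L,\qquad
d\int_0^1\!f(\omega,\omega_1,x)f(\omega,\omega_2,x)\,dx\leq0.1L.
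$$
For fixed $\omega$, consider the law of $f(\omega,\omega_1,\cdot)$ in $L^2[0,1]$. By continuity, the bound on the scalar product holds for every two points of its support, and we can take these points to be equal.
\qed

\medskip
Let $U$ consist of $N$ and a new sequence $(\omega^{0,j})_{j\geq1}$ of uniform variables, and define
\begin{equation}
w^r=e^y\prod_{j\leq N}\bigl(1-f(\omega,\omega_r,\omega^{0,j})\bigr),\qquad
z^r=1+\theta w^r,\qquad
\eta_0^r=\frac{w^r}{z^r},\qquad
\bar z=\e_rz^r,
\label{cavitydef}
\end{equation}
where $\e_r$ is the expectation in $\omega_r$ only. Let $\te$ refer to the probability under which $\omega$, $U$ and $(\omega^i)_{i\geq1}$ keep their joint law and, given these variables, the $\omega_r$ are i.i.d.\ with the density $z^r/\bar z$. The following is our analogue of the cavity equations for the pure states in \cite{P1RSB}.

\begin{theorem}\label{ThCavity}
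Along the chosen subsequence, the spin array $(h_i^r)_{i\geq0,r\geq1}$ of $G_{n+1}$ converges to an array of conditionally independent Bernoulli variables whose means are $(\eta_i^r)_{i\geq0,r\geq1}$ under $\te$. In particular, this array is exchangeable in $i\geq0$. Moreover,
\begin{equation}
F_{n+1}(y)-F_n(y)\to\e\log\bar z-\e\log\e_r\prod_{j\leq N'}\bigl(1-\theta\eta_{2j-1}^r\eta_{2j}^r\bigr).
\label{ASSlimit}
\end{equation}
\end{theorem}
\noindent\textbf{Proof.}
Fix $k$, and let $A$ be the set of neighbors of $0$. We may condition on its size. The set $A$ is independent of $G$ and is disjoint from $[k]$ with probability tending to one. By symmetry and Theorem \ref{ThAdd}, we can assume that $D_\gamma$ is additive on the subsets of $A\cup[k]$. By Lemma \ref{LemCompare}, the largest size of a set in $\gamma^+$ that avoids $W\subseteq[k]$ is
$$
\alpha(\gamma)+\max\bigl(-D_\gamma(W),\,1-D_\gamma(W\cup A)\bigr)
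=\alpha(\gamma)-\sum_{i\in W}h_i(\gamma)+\prod_{j\in A}\bigl(1-h_j(\gamma)\bigr),
$$
and the largest size of a set in $\gamma^+$ that avoids $0$ is $\alpha(\gamma)$. It follows that
\begin{equation}
h_0(\gamma^+)=\Delta(\gamma)=\prod_{j\in A}\bigl(1-h_j(\gamma)\bigr),\qquad h_i(\gamma^+)=h_i(\gamma)\ \mbox{ for } 1\leq i\leq k.
\label{WP}
\end{equation}
Let $\Psi$ be a function of the spins with $0\leq i\leq k$ and $r\leq q$. By the remark following (\ref{increment}), its expectation for $G_{n+1}$ equals
$$
\e\,\frac{\bigl\la\Psi\prod_{r\leq q}e^{y\Delta(\gamma_r)}\bigr\ra}{\la e^{y\Delta}\ra^q}+o(1).
$$
Since $1\leq e^{y\Delta}\leq e^y$, we can use (\ref{WP}) everywhere in this expression, at the cost of another $o(1)$. If we approximate $x^{-q}$ uniformly on $[1,e^y]$ by polynomials, the expression becomes a linear combination of joint moments of the spin array of $G$. We can therefore pass to the limit, in which $\la\,\cdot\,\ra$ turns into the average over the $\omega_r$ and the Bernoulli variables. Given $N$ and all the uniform variables, the product in (\ref{WP}) for the replica $r$ is Bernoulli with mean $e^{-y}w^r$, independently of the spins at the sites $1,\ldots,k$. Hence $e^{y\Delta}$ has conditional mean $z^r$, and after the change of density $\Delta$ is Bernoulli with mean $w^r/z^r$. This proves the convergence. Exchangeability is inherited from $G_{n+1}$.

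The selected pairs $\{u_j,v_j\}$ are disjoint with probability tending to one. A set stays independent if it avoids one vertex from each of them, so Theorem \ref{ThAdd} gives
$$
\Delta'(\gamma)=-\sum_j\min\bigl(h_{u_j}(\gamma),h_{v_j}(\gamma)\bigr)=-\sum_jh_{u_j}(\gamma)h_{v_j}(\gamma)
$$
with probability tending to one. We now obtain (\ref{ASSlimit}) from (\ref{ASS}) by conditioning on the numbers of new edges and approximating the logarithm by polynomials. The conditioning can be removed because $|\Delta|\leq1$ and $|\Delta'|$ is at most the number of selected pairs.
\qed

\section{Consequences of the cavity equations}\label{Sec5}

We will eliminate $\omega_r$ by a contraction argument, in the spirit of the high temperature arguments in \cite{Talagrand,PKsat}. There is one difficulty. The mean of $w$ in (\ref{defw}) is $e^{y-d\e\eta}$, so the map in (\ref{SP}) expands changes of the mean of $\eta$ by a factor of about $2L$. However, it also reverses their sign, and we will combine this with the symmetry between the new site and the old ones. The next lemma shows that all other changes are contracted.

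\begin{lemma}\label{LemContract}
Let $(\eta,\eta')$ be a random pair with both marginals in $\CC$. Define $w,w'$ as in (\ref{defw}), using the same $N$ and i.i.d.\ copies of this pair, and let $m=\e w$ and $m'=\e w'$. Then $m\leq d^{-0.75}$, $\e w^2\leq d^{0.1}m^2\leq d^{-1.4}$, and
\begin{equation}
\e(w-w')^2\leq2d^{0.1}(m-m')^2+d^{-1/3}\,\e(\eta-\eta')^2.
\label{contract}
\end{equation}
\end{lemma}
\noindent\textbf{Proof.}
Since $N$ is Poisson, $m=e^{y-d\e\eta}$ and $\e ww'=mm'e^{d\e\eta\eta'}$. The first two claims follow from (\ref{defC}) and $y\leq1.05L$. Let $a=d\e\eta^2$, $b=d\e\eta'^2$, $\kappa=d\e(\eta-\eta')^2$ and $R=0.1L$. Then $a,b\leq R$ and, by the Cauchy--Schwarz inequality, $(a-b)^2\leq4R\kappa$. Therefore,
$$
\e\Bigl(\frac wm-\frac{w'}{m'}\Bigr)^2=\bigl(e^{a/2}-e^{b/2}\bigr)^2+2e^{(a+b)/2}\bigl(1-e^{-\kappa/2}\bigr)\leq e^R(R+1)\kappa.
$$
Writing $w-w'=(m-m')w/m+m'(w/m-w'/m')$, we obtain (\ref{contract}) with the coefficient $2(R+1)d^{-0.4}\leq d^{-1/3}$ in the last term.
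\qed

\begin{lemma}\label{LemUnique}
For $y\in[y_-,y_+]$, the equation (\ref{SP}) has at most one solution in $\CC$. For $y=y_+$, it has none.
\end{lemma}
\noindent\textbf{Proof.}
Let $(\eta,\eta')$ be a coupling of two solutions that minimizes $V=\e(\eta-\eta')^2$. In the notation of Lemma \ref{LemContract}, let $z=1+\theta w$, $z'=1+\theta w'$ and $Q=\e(w-w')^2$. The pair $(w/z,w'/z')$ is another coupling of the same laws, and
\begin{equation}
\frac wz-\frac{w'}{z'}=\frac{w-w'}{zz'}.
\label{difference}
\end{equation}
Hence $V\leq Q$. The mean of (\ref{difference}) is $\e\eta-\e\eta'$, whose product with $m-m'$ is nonpositive. Since $0\leq1-1/(zz')\leq w+w'$, this gives
$$
(m-m')^2\leq(m-m')\,\e(w-w')\Bigl(1-\frac1{zz'}\Bigr)\leq2d^{-0.7}|m-m'|\,Q^{1/2}.
$$
By (\ref{contract}), $Q\leq(8d^{-1.3}+d^{-1/3})Q$, so $Q=V=0$.

Any solution in $\CC$ satisfies $\e\eta\geq\e w-\e w^2\geq m/2$. If $y=y_+$ then $m\geq d^{1.05-2.01}=d^{-0.96}$, which contradicts $\e\eta\leq2.01L/d$ for large $d$.
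\qed

\medskip
We return to the subsequence fixed in Section \ref{Sec4}, along which (\ref{high}) holds.

\begin{theorem}\label{ThHidden}
The function $f$ in (\ref{AH}) is almost surely equal to its average over $\omega_r$. For almost all $\omega$, the conditional law of $\eta_i^r$ given $\omega$ is a solution of (\ref{SP}) in $\CC$.
\end{theorem}
\noindent\textbf{Proof.}
Let $\rho^r=\int_0^1f(\omega,\omega_r,x)\,dx$ and let $m^r=e^{y-d\rho^r}$, which is the average of $w^r$ over $U$. Define
$$
V=\e(\eta_1^1-\eta_1^2)^2,\qquad Q=\e(w^1-w^2)^2,\qquad M=\e(m^1-m^2)^2,
$$
where the superscripts inside the parentheses are replica indices. By Lemma \ref{LemApriori}, we can apply Lemma \ref{LemContract} conditionally on $\omega,\omega_1,\omega_2$ to get
\begin{equation}
Q\leq2d^{0.1}M+d^{-1/3}V.
\label{QMV}
\end{equation}
We will bound both $V$ and $M$ in terms of $Q$ by exchanging the sites $0$ and $1$ in Theorem \ref{ThCavity}.

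Let us first show that
\begin{equation}
\te(\eta_1^1-\eta_1^2)^2\leq\te(\eta_0^1-\eta_0^2)^2.
\label{swap}
\end{equation}
The mixed terms on the two sides agree, because $\te\eta_i^1\eta_i^2=\te h_i^1h_i^2$. The squares are not joint moments of the spins, and we treat them as follows. Given $\omega$ and $U$, regard each $\eta_i^r$ as a function $\phi_i$ of $\omega_r$, in the $L^2$ space of the density $z^r/\bar z$. Then $\phi_0$ is fixed and $\phi_1,\phi_2,\ldots$ are i.i.d. Let $K$ be the average of the operator $\phi_1\otimes\phi_1$ over $\omega^1$, so that $0\leq K\leq1$ and ${\rm tr}\,K\leq1$. For $i\in\{0,1\}$ and $j\geq1$,
$$
\e(\phi_i,K^j\phi_i)=\e(\phi_i,\phi_2)(\phi_2,\phi_3)\cdots(\phi_{j+1},\phi_i).
$$
Each scalar product on the right involves two different sites. If we use a separate replica for each of them, the right hand side becomes a joint moment of the spins under $\te$, so it is the same for $i=0$ and $i=1$. The polynomial $P_k=1-(1-K)^k$ has no constant term and satisfies $0\leq P_k\leq1$. Therefore,
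$$
\e\,{\rm tr}(KP_k)=\e(\phi_1,P_k\phi_1)=\e(\phi_0,P_k\phi_0)\leq\e\|\phi_0\|^2.
$$
As $k\to\infty$, the left hand side increases to $\e\,{\rm tr}\,K=\e\|\phi_1\|^2$, and (\ref{swap}) follows.

For two replicas, the density of $\te$ with respect to $\e$ is $z^1z^2/(\bar z)^2$, and $z^1,z^2,\bar z\geq1$. By (\ref{difference}), the right hand side of (\ref{swap}) is at most $Q$. The left hand side is at least $\e(\eta_1^1-\eta_1^2)^2(\bar z)^{-2}$. By Jensen's inequality, the average of $(\bar z)^{-2}$ over $U$ is at least $(1+d^{-0.75})^{-2}\geq1/2$. We conclude that
\begin{equation}
V\leq2Q.
\label{VQ}
\end{equation}

Next, $\rho^r$ is the limit of the averages of $h_i^r$ over $i\geq2$, so $m^r$ is not affected by exchanging the sites $0$ and $1$. Since $m^r$ is a decreasing function of $\rho^r$,
$$
\te(\eta_0^1-\eta_0^2)(m^1-m^2)=\te(h_1^1-h_1^2)(m^1-m^2)=\te(\rho^1-\rho^2)(m^1-m^2)\leq0.
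$$
By (\ref{difference}), the left hand side equals $\e(w^1-w^2)(m^1-m^2)(\bar z)^{-2}$. Without the last factor, this expectation would be $M$. Hence
$$
M\leq\e(w^1-w^2)(m^1-m^2)\bigl(1-(\bar z)^{-2}\bigr).
$$
We have $0\leq1-(\bar z)^{-2}\leq2\e_rw^r$, and the average of $(\e_rw^r)^2$ over $U$ is at most $d^{-1.4}$. As $m^1-m^2$ does not depend on $U$, the Cauchy--Schwarz inequality gives $M\leq2d^{-0.7}(QM)^{1/2}$, that is,
\begin{equation}
M\leq4d^{-1.4}Q.
\label{MQ}
\end{equation}
Together, (\ref{QMV}), (\ref{VQ}) and (\ref{MQ}) imply that $Q\leq(8d^{-1.3}+2d^{-1/3})Q$. Thus $Q=V=0$, which is the first claim.

We can now drop the index $r$ from $\eta_i^r$, and the change of density is trivial. Let $\pi^\omega\in\CC$ be the law of $\eta_1$ given $\omega$. For every $i\geq0$, the variable $\eta_i$ is the limit of the averages of $h_i^r$ over $r$, so the sequence $(\eta_i)_{i\geq0}$ is exchangeable. Since $\pi^\omega$ is the limiting empirical measure of $(\eta_i)_{i\geq2}$, the variables $\eta_0$ and $\eta_1$ have the same conditional law given $\pi^\omega$. By (\ref{cavitydef}), this is the equation (\ref{SP}) for $\pi^\omega$.
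\qed

\section{Proof of Theorem \ref{Th2}}\label{Sec6}

Consider the function
$$
\psi(y)=\limsup_{n\to\infty}\frac{F_n(y)}{ny},\qquad y\in[y_-,y_+].
$$
It is continuous, because $0\leq F_n'(y)\leq n$, and nonincreasing, because $Z(G)^{1/y}$ is nonincreasing in $y$. Since $Z(G)\geq e^{y\alpha(G)}$ for good graphs,
\begin{equation}
\liminf_{n\to\infty}\frac{F_n(y)}{ny}\geq\alpha_d.
\label{trivial}
\end{equation}
In order to apply the results of the last two sections, we need to know that $\psi(y)>\alpha_d$ for some $y$.

\begin{lemma}\label{LemStart}
We have $\psi(y_-)>\alpha_d$.
\end{lemma}
\noindent\textbf{Proof.}
Let $t=10^{-3}$ and $x=2-2t-\eps$. Let $X$ be a uniformly random set of $\lfloor nd^{-t}\rfloor$ vertices, independent of $G_n$. The subgraph induced on $X$ is an Erd\H{o}s--R\'enyi graph whose average degree tends to $d^{1-t}$. By (\ref{BGT}) and (\ref{Frieze}), with probability tending to one it has an independent set $J$ of size at least $x\ell$. Therefore, with probability tending to one, $G_n$ is good and the conditional probability given $G_n$ that $X$ contains such a set is at least $1/2$. Fix a graph with these properties.

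The peak $I$ of the cluster of $J$ has size at least $x\ell$. Since $2g(x)+\eps\leq4t+3\eps<g(1.995)$, property (b) improves the bound $|I\cap J|>1.9\ell$ to $|I\cap J|>1.995\ell$. On the other hand, a given peak has more than $1.995\ell$ vertices in $X$ with probability at most $2^{3\ell}d^{-1.995t\ell}$. Hence there are at least $2^{-3\ell-1}d^{1.995t\ell}$ clusters with $\alpha(\gamma)\geq x\ell$. For $y=y_-$, this gives
$$
\frac{\log Z(G_n)-y\alpha(G_n)}{\ell L}\geq1.995t-\frac3L-0.995(2t+2\eps)\geq0.005t-2\eps-\frac3L.
$$
The right hand side is positive for large $d$.
\qed

\medskip
\noindent\textbf{Proof of Theorem \ref{Th2}.}
Suppose that $\psi(y)>\alpha_d$, and take $\delta>0$ such that $\psi(y)>\alpha_d+2\delta$. Call $n$ \emph{high} if it satisfies (\ref{high}). There are infinitely many high $n$, so by Theorem \ref{ThHidden} and Lemma \ref{LemUnique} the equation (\ref{SP}) has a unique solution $\pi_y\in\CC$. Moreover, for every subsequence of high $n$ as in Section \ref{Sec4}, we have $\pi^\omega=\pi_y$ almost surely, and the right hand side of (\ref{ASSlimit}) equals $y\PP(y,\pi_y)$. If we write $a_n=F_n(y)/y$ and $\PP=\PP(y,\pi_y)$, this means that
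\begin{equation}
a_{n+1}-a_n\to\PP\ \mbox{ along high } n.
\label{alonghigh}
\end{equation}

We claim that all large $n$ are high. If not, there are infinitely many $n$ such that $n$ is high and $n+1$ is not, and (\ref{alonghigh}) gives $\PP\leq\alpha_d+\delta$. Take a large $n'$ with $a_{n'}\geq n'(\alpha_d+2\delta)$, and let $n$ be the last integer before $n'$ that is not high. Then $n\to\infty$ together with $n'$ and, by (\ref{bounded}) and (\ref{alonghigh}),
$$
a_{n'}\leq n(\alpha_d+\delta)+O(1)+(n'-n)\bigl(\PP+o(1)\bigr)\leq n'\bigl(\alpha_d+\delta+o(1)\bigr),
$$
which is a contradiction. Thus (\ref{alonghigh}) holds along all $n$, and $a_n/n\to\PP(y,\pi_y)$. The convergence of the spin array for this $y$ follows from Theorems \ref{ThCavity} and \ref{ThHidden}.

By Lemma \ref{LemUnique}, there is no solution in $\CC$ at $y_+$, so $\psi(y_+)=\alpha_d$. Let $y_*$ be the smallest $y$ with $\psi(y)=\alpha_d$. Lemma \ref{LemStart} shows that $y_*>y_-$. The first case of (\ref{Th2eq}) has just been proved for $y<y_*$, and the second case follows from (\ref{trivial}) and the monotonicity of $\psi$. Finally, let $y\uparrow y_*$ along a sequence for which $\pi_y$ converges weakly to some $\pi_{y_*}\in\CC$. The functional $\PP$ and the law of the right hand side of (\ref{SP}) are continuous in $(y,\pi)$. Therefore, $\pi_{y_*}$ solves (\ref{SP}) at $y_*$, and
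\begin{equation}
\alpha_d=\psi(y_*)=\lim_{y\uparrow y_*}\PP(y,\pi_y)=\PP(y_*,\pi_{y_*}).
\label{attained}
\end{equation}
By Lemma \ref{LemUnique}, this solution is unique and $y_*<y_+$.
\qed

\section{Proof of Theorem \ref{Th1}}\label{Sec7}

In view of (\ref{attained}), it remains to show that $\alpha_d\leq\PP(y,\pi)$ for all $y>0$ and all $\pi$. This is the bound of Franz and Leone \cite{FL} and Panchenko and Talagrand \cite{PT}. For completeness, we give their interpolation directly at zero temperature.

Let $(u_k)_{k\geq1}$ be the points of a Poisson process on $\mathbb{R}$ with intensity $e^{-yu}du$, in decreasing order. If $(X_k)$ are bounded, i.i.d.\ and independent of this process, then the points $u_k+X_k$ form a Poisson process with intensity $\e e^{yX_1}\,e^{-yu}du$. Hence
\begin{equation}
\e\max_k(u_k+X_k)=\e u_1+\frac1y\log\e e^{yX_1}.
\label{shift}
\end{equation}
We consider two kinds of random $\{0,1\}$-valued functions of $(\sigma,k)\in\{0,1\}^n\times\mathbb{N}$. A \emph{real spin} is $\sigma_i$, with $i$ uniform on $[n]$. A \emph{virtual spin} is $\tau_k$, where we first sample $\eta$ from $\pi$ and then let $(\tau_k)$ be i.i.d.\ Bernoulli with mean $\eta$. For $t\in[0,1]$, let
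$$
H_t(\sigma,k)=u_k+\sum_{i\leq n}\sigma_i-\sum_{(a,b)}a(\sigma,k)\,b(\sigma,k).
$$
The last sum is over independent Poisson numbers of real--real, real--virtual and virtual--virtual pairs, with means $tdn/2$, $(1-t)dn$ and $tdn/2$, and all the spins are sampled independently. Let $\varphi(t)=\e\max H_t$.

For a spin $a$, let $\kappa(a)=\min(1,\max H_t-\max_{\{a=0\}}H_t)$, with the maximum over the empty set equal to $-\infty$. Since $\{ab=0\}=\{a=0\}\cup\{b=0\}$, subtracting $ab$ from $H_t$ lowers its maximum by $\min(\kappa(a),\kappa(b))$. Let $p_1(s)$ and $p_2(s)$ be the conditional probabilities, given $H_t$, that $\kappa(a)>s$ for a new real spin and for a new virtual spin. Differentiating the Poisson means, we get
$$
\varphi'(t)=-\frac{dn}{2}\,\e\int_0^1\bigl(p_1(s)-p_2(s)\bigr)^2ds\leq0.
$$

At $t=0$, each vertex is paired with a Poisson number, of mean $d$, of virtual spins $\tau^j$, and the maximum over its own spin contributes $\prod_j(1-\tau_k^j)$. Applying (\ref{shift}) conditionally on the pairings and on the variables $\eta$, we obtain
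$$
\varphi(0)=\e u_1+\frac ny\,\e\log(1+\theta w).
$$
At $t=1$, the maxima over $\sigma$ and over $k$ separate. The real--real pairs form a multigraph with $d/2$ loops on average, in which distinct vertices are joined independently with probability $1-e^{-d/n}\leq d/n$. Using (\ref{shift}) again,
$$
\varphi(1)\geq\e u_1+\e\alpha(G_n)-\frac d2+\frac{dn}{2y}\,\e\log(1-\theta\eta_1\eta_2).
$$
Dividing the inequality $\varphi(1)\leq\varphi(0)$ by $n$ and letting $n\to\infty$ gives $\alpha_d\leq\PP(y,\pi)$.

Together with (\ref{attained}), this proves (\ref{main}), with the minimum attained at $y_*$ and $\pi_*=\pi_{y_*}$. The smooth function $y\mapsto\PP(y,\pi_*)$ is minimal over $(0,\infty)$ at $y_*$, so its derivative vanishes there.
\qed

\end{document}
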